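\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fr}{\mathbb{F}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Hd}{H_{\mathrm{def}}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mob}{\textnormal{M\"ob}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rmap}{\longrightarrow}

\begin{document}
\title{Deformations of elliptic groupoids and smooth rigidity of Kleinian groups}
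\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that deformation cohomology controls the actual deformations of a class of non-proper Lie groupoids. They come from actions of finitely generated groups on closed manifolds and are singled out by a connectivity condition that plays the role of ellipticity. For these groupoids $\Hd^2$ is finite dimensional and the nearby actions are determined, up to smooth conjugacy, by a point of $\Hd^2$. In particular, infinitesimal rigidity implies rigidity. The class contains the actions of one-ended Borel Anosov groups on flag manifolds. As an application, every small smooth perturbation of the action on $S^n$ of a Zariski dense one-ended convex cocompact group is smoothly conjugate to a M\"obius action. The same holds for Fuchsian surface groups on $S^2$ and, when $n\geq 2$, for all lattices.
\end{abstract}

\maketitle
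\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cohomology theory attached to a deformation problem is expected to describe the nearby structures themselves, and not only their first order approximations. For a Lie groupoid $\G$ the relevant theory is the deformation cohomology $\Hd^*(\G)$ of Crainic, Mestre and Struchiner \cite{CMS}, who propose $\Hd^2(\G)$ as the tangent space to the moduli space. They confirm this picture for compact groupoids: averaging kills $\Hd^2(\G)$, and proper deformations are trivial. Without properness there is no averaging, and $\Hd^2(\G)$ is often infinite dimensional or non-Hausdorff.

The difficulty is already present for the action groupoid $\G=\Gamma\ltimes M$ of a finitely generated group on a closed manifold, for which
\[ \Hd^k(\G)\cong H^{k-1}(\Gamma,\X(M)). \]
Whether $\Hd^2(\G)=0$ implies rigidity is then the question, going back to Zimmer \cite{Zimmer}, of extending Weil's theorem \cite{Weil} to groups of diffeomorphisms. The general answers that we know of assume tame homotopy operators for the deformation complex, and these have been constructed mainly for isometric or homogeneous actions; see \cite{Fisher}. The purpose of this paper is to give a geometric condition, involving no invariant structure on $M$, under which the whole picture of \cite{CMS} holds.

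Let $\rho_0$ be a smooth action of $\Gamma$ on a closed connected Riemannian manifold $M$. It induces an action $(\gamma,\xi)\mapsto\gamma\xi$ on $T^*M$. Fix a finite generating set $S$ and consider the Cayley graph with edges $\{\gamma,a\gamma\}$, $a\in S$.

\begin{dfn}\label{dfn-elliptic}
The groupoid $\G=\Gamma\ltimes M$ is \emph{elliptic} if there is $R\geq1$ such that, for every covector $\xi\neq0$, the set $\{\gamma:|\gamma\xi|>R\}$ is non-empty and any two of its elements are joined by a path with vertices in $\{\gamma:|\gamma\xi|>1\}$.
\end{dfn}

Changing $S$ or the metric only changes $R$. The name is justified by the first result.

\begin{thm}[Finiteness]\label{thm-finite}
If $\G$ is elliptic, then $\Hd^1(\G)$ and $\Hd^2(\G)$ are finite dimensional.
\end{thm}

The main general theorem is its non-linear counterpart. We view actions of $\Gamma$ as points of $\Diff(M)^S$, with the $C^\infty$ topology.

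\begin{thm}[The moduli space]\label{thm-moduli}
If $\G$ is elliptic, then there are a neighbourhood $\mathcal U$ of $\rho_0$ in $\Diff(M)^S$ and smooth maps
\[ \kappa:\mathcal U\rmap \Hd^2(\G),\qquad \mathcal U\ni\rho\mapsto\psi_\rho\in\Diff(M), \]
with $\kappa(\rho_0)=0$ and $\psi_{\rho_0}=\id$, such that:
\begin{enumerate}
\item[(i)] the differential of $\kappa$ at $\rho_0$ sends each cocycle to its cohomology class;
\item[(ii)] if $\rho,\rho'\in\mathcal U$ are actions of $\Gamma$ and $\kappa(\rho)=\kappa(\rho')$, then $\psi_\rho^{-1}\rho\,\psi_\rho=\psi_{\rho'}^{-1}\rho'\psi_{\rho'}$;
\item[(iii)] if $\Hd^1(\G)=0$, then $\kappa$ is invariant under conjugation by diffeomorphisms close to the identity.
\end{enumerate}
\end{thm}

Thus the actions near $\rho_0$ depend, up to smooth conjugacy, on at most $\dim\Hd^2(\G)$ parameters, and in case (iii) the local moduli space injects into $\Hd^2(\G)$. Nothing is assumed about $\Hd^3(\G)$, and $\Gamma$ need not be finitely presented. Two classical statements of Kodaira--Spencer theory follow.

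\begin{crl}[Rigidity and completeness]\label{crl-rigid}
Let $\G$ be elliptic.
\begin{enumerate}
\item[(i)] If $\Hd^2(\G)=0$, then every action close to $\rho_0$ is smoothly conjugate to $\rho_0$, and every strict deformation of $\G$ is trivial.
\item[(ii)] If $(\rho_b)_{b\in B}$ is a smooth family of actions through $\rho_0$ whose variation map $T_0B\to\Hd^2(\G)$ is onto, then every action close to $\rho_0$ is smoothly conjugate to some $\rho_b$.
\end{enumerate}
\end{crl}

Ellipticity can be checked by coarse geometry. It holds for cocompact lattices of semisimple groups acting on flag manifolds, and also for many groups of infinite covolume.

\begin{thm}[Anosov groups]\label{thm-anosov}
Let $\Gamma$ be a Borel Anosov subgroup of a connected semisimple Lie group $G$ with finite centre, let $P$ be a proper parabolic subgroup and let $\G=\Gamma\ltimes G/P$. If $\Gamma$ is one-ended, then $\G$ is elliptic. If $\Gamma$ is torsion free, not cyclic and not one-ended, then $\Hd^2(\G)$ is infinite dimensional.
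\end{thm}

For instance, the action of a Hitchin representation \cite{Labourie} on projective space has a finite dimensional space of deformations inside the full diffeomorphism group. In the conformal case we determine all the deformations. Let $\Mob(S^n)$ be the M\"obius group.

\begin{thm}[Rigidity of Kleinian groups]\label{thm-klein}
Let $\Gamma\subset\Mob(S^n)$ be a finitely generated discrete group with discrete centralizer, such that $\Gamma\ltimes S^n$ is elliptic. Then every smooth action of $\Gamma$ on $S^n$ close to the given one is smoothly conjugate to an action by M\"obius transformations. The hypotheses hold if:
\begin{enumerate}
\item[(a)] $\Gamma$ is convex cocompact and one-ended, and its limit set lies in no round sphere of codimension two; or
\item[(b)] $n\geq2$ and $\Gamma$ is a lattice, cocompact or not.
\end{enumerate}
\end{thm}

The M\"obius action obtained is close to the given one. So a smooth action of a closed surface group on $S^2$ which is close to a quasi-Fuchsian action is itself quasi-Fuchsian, after a smooth change of coordinates. For $n\geq3$, lattices are locally rigid in $\Mob(S^n)$ \cite{Weil,GR}, so all of them are locally rigid in $\Diff(S^n)$.

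For $n=1$, Theorem \ref{thm-klein} is due to Ghys \cite{Ghys1}, who later proved a global version \cite{Ghys2}. Cocompact lattices were treated by Yue \cite{Yue}; for their higher rank analogues see Kanai \cite{Kanai} and Katok--Spatzier \cite{KS}. For convex cocompact groups, Sullivan's stability theorem \cite{Sullivan} gives a topological conjugacy on the limit set. As far as we know, Theorem \ref{thm-klein} is new for non-uniform lattices and for groups of infinite covolume. In the latter case the theorem produces an invariant conformal structure which is smooth across a limit set that is typically fractal.

The proof replaces the averaging operator of \cite{CMS} by a microlocal one: near each covector we evaluate a cochain on a group element that stretches that covector. Several ingredients have well-known sources. Stretching of covectors makes a composition operator small on high Sobolev spaces, as in the theory of transfer operators \cite{BT,FRS}. Connectivity of superlevel sets in a Cayley graph is the idea behind the Bieri--Neumann--Strebel invariant \cite{BNS}. The gauge is fixed with the Nash--Moser theorem \cite{Hamilton}. In the conformal case, a Knapp--Stein operator takes the role that the Schwarzian derivative has on the circle.

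Our results concern action groupoids of discrete groups and their suspension foliations (Remark \ref{rmk-fol}). Groupoids with positive dimensional isotropy are not treated, and ``close'' always refers to the $C^\infty$ topology.

\section{The deformation complex of an action}

In this section we fix notation and describe $\Hd^1$ and $\Hd^2$ in terms of generators.

\subsection{Some notation}
For a diffeomorphism $f$ we write $f^*$ for the pull-back of vector fields, and $f\xi=\xi\circ(df)^{-1}$ for covectors. A small vector field $u$ defines a diffeomorphism $\varphi_u(x)=\exp_x u(x)$, and we write $u=\log\varphi_u$. For $\chi$ close to the identity,
\begin{equation}\label{eq-A}
\frac{d}{dt}\Big|_{t=0}\log(\chi\circ\varphi_{tv})=A_\chi v,
\end{equation}
where $A_\chi$ is an endomorphism of $TM$ depending smoothly on the $1$-jet of $\chi$, and $A_{\id}=1$.

Let $\Fr$ be the free group on $S$ and $\Rel$ the kernel of $\Fr\to\Gamma$. Points of $\D=\Diff(M)^S$ are homomorphisms $\Fr\to\Diff(M)$. We call them \emph{tuples}, and reserve the word \emph{action} for those that kill $\Rel$. Put $\Co=\X(M)^S$. A chart of $\D$ around $\rho_0$ is
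\[ \ell(\rho)=\big(\log(\rho_0(a)^{-1}\rho(a))\big)_{a\in S}\in\Co. \]

\subsection{Low degrees}
Given a tuple $\rho$, write $g^*=\rho(g)^*$. Every $c\in\Co$ extends uniquely to a map $\Fr\to\X(M)$, depending on $\rho$, with
\begin{equation}\label{eq-cocycle}
c(g'g)=c(g)+g^*c(g').
\end{equation}
This is the rule obeyed by the velocity $c(g)=\frac{d}{dt}|_{t=0}\,\rho(g)^{-1}\rho_t(g)$ of a curve of tuples through $\rho$. For $u\in\X(M)$ put $(\delta^\rho u)(g)=g^*u-u$. The curve $\varphi_{tu}^{-1}\rho\,\varphi_{tu}$ has velocity $-\delta^\rho u$. We omit the superscript when $\rho=\rho_0$.

Let $Z\subset\Co$ be the space of cocycles, i.e.\ of those $c$ whose extension with respect to $\rho_0$ vanishes on $\Rel$. By \cite[\S\S3.2--3.3]{CMS},
\[ \Hd^1(\G)\cong\ker\delta=\X(M)^\Gamma,\qquad \Hd^2(\G)\cong Z/\delta\X(M). \]
Up to sign, the variation map of a family sends a tangent vector to the class of the corresponding velocity.

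\begin{rmk}\label{rmk-strict}
A strict deformation of $\G$ is a smooth family of groupoid structures on the fixed manifolds $\Gamma\times M\rightrightarrows M$. On each component $\{\gamma\}\times M$, the source and target maps are local diffeomorphisms homotopic to diffeomorphisms, hence are diffeomorphisms. The components are therefore bisections and, by continuity, they multiply as in $\Gamma$. So every strict deformation is equivalent to one given by a smooth path of actions.
\end{rmk}

\section{First examples}

We now verify ellipticity for the groups mentioned in the introduction.

\subsection{Hyperbolic groups}
Call an action of a hyperbolic group \emph{quasi-Anosov} if $\sup_k|\gamma_k\xi|=\infty$ for every covector $\xi\neq0$ and every bi-infinite geodesic $(\gamma_k)_{k\in\mathbb Z}$ in the Cayley graph. The name, and the first step of the next proof, come from the case $\Gamma=\mathbb Z$ studied by Ma\~n\'e \cite{Mane}.

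\begin{prop}\label{prop-hyp}
A quasi-Anosov action of a one-ended hyperbolic group is elliptic.
\end{prop}

\begin{proof}
There is $N$ such that $\max_k|\gamma_k\xi|>2|\gamma_0\xi|$ for all $\xi\neq0$ and all geodesic segments $(\gamma_k)_{|k|\leq N}$. Otherwise, translate counterexamples on the right so that $\gamma_0=e$, normalize $|\xi|=1$ and pass to a limit; this gives a covector bounded along a bi-infinite geodesic.

Fix $\xi\neq0$ and put $f(\gamma)=\log|\gamma\xi|$. This function is Lipschitz, uniformly in $\xi$. Let $m$ be a vertex of a geodesic $[p,q]$. As long as we are at distance at least $N$ from both ends, we can move along $[p,q]$ by at most $N$ and increase $f$ by $\log2$. Starting from $m$, this process stops within distance $N$ of one end. Hence, with constants $\lambda,C>0$ independent of $\xi$,
\begin{equation}\label{eq-V}
f(m)\leq\max\{f(p)-\lambda d(m,p),\ f(q)-\lambda d(m,q)\}+C.
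\end{equation}

Let $Y\subset\partial\Gamma$ be the set of accumulation points of $\{f\leq0\}$. Letting $q$ tend to $y\in Y$ inside $\{f\leq 0\}$, we see from \eqref{eq-V} that $f\to-\infty$ along every geodesic ray ending at $y$. If $Y$ had two points, $f$ would be bounded above on a geodesic joining them. So $Y$ has at most one point. The boundary of a one-ended hyperbolic group is connected and has no cut point \cite{Bowditch,Swarup}, hence $\partial\Gamma\setminus Y$ is connected.

Let $y\in\partial\Gamma\setminus Y$. Geodesics between vertices close to $y$ stay close to $y$, so all vertices sufficiently close to $y$ lie in one component of the graph $\{f>0\}$. This component is a locally constant function of $y$, hence is independent of $y$.

Finally, let $f(m)>C$ and choose a bi-infinite geodesic through $m$. By \eqref{eq-V}, $f\geq f(m)-C>0$ on one of its two halves. That half ends outside $Y$, so $m$ belongs to the component just found. As $f$ is unbounded above, Definition \ref{dfn-elliptic} holds with $R=e^C$.
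\end{proof}

\subsection{Flag manifolds}
Let $G$ be connected semisimple with finite centre, and $K$ a maximal compact subgroup. The Killing form identifies the cotangent space at a point of $G/P$ with the nilradical of its stabilizer. So each covector $\xi$ corresponds, equivariantly, to a nilpotent element $X$ of the Lie algebra, and $|\xi|=|X|$ for suitable $K$-invariant norms.

A Borel Anosov subgroup is a subgroup which is Anosov with respect to a minimal parabolic $P_0$. We use the following properties \cite{GGKW,KLP}. The group $\Gamma$ is hyperbolic, and there is a map $\beta:\partial\Gamma\to G/P_0$ sending distinct points to opposite flags. If a sequence in $\Gamma$ converges to $y\in\partial\Gamma$ (for the left invariant word metric) and has Cartan decompositions $k_i\exp(H_i)k_i'$, then $\alpha(H_i)\to\infty$ for all positive roots $\alpha$, and $k_iP_0\to\beta(y)$.

\begin{prop}\label{prop-anosov}
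The action of a Borel Anosov subgroup on $G/P$ is quasi-Anosov.
\end{prop}

\begin{proof}
Suppose that $X$ is nilpotent and that $\Ad(\gamma_i)X$ is bounded along a bi-infinite geodesic. The sequence $\gamma_i^{-1}=k_i\exp(H_i)k_i'$ converges to distinct points $y_\pm$ as $i\to\pm\infty$. Boundedness forces the components of $\Ad(k_i^{-1})X$ in the negative root spaces to tend to zero. Hence $X$ lies in the stabilizers of both $\beta(y_+)$ and $\beta(y_-)$. The intersection of two opposite minimal parabolic subalgebras consists of semisimple elements, so $X=0$.
\end{proof}

\begin{prop}\label{prop-lattice}
The action of a cocompact lattice of $G$ on $G/P$ is elliptic.
\end{prop}

\begin{proof}
Let $X\neq0$ be nilpotent. We show that $\{g\in G:|\Ad(g)X|>R\}$ is non-empty and path connected for all $R$. By the Jacobson--Morozov theorem, after conjugating $X$ there is $H$ with $\mathrm{ad}\,H$ symmetric and $[H,X]=2X$. Let $Q$ be the connected group corresponding to the non-negative eigenvalues of $\mathrm{ad}\,H$, so that $G=KQ$. For $k\in K$ and $q\in Q$, the function $t\mapsto|\Ad(k\exp(tH)q)X|$ increases to infinity. So two points of our set can be joined inside it: take a path in $K\times Q$ and insert $\exp(tH)$ with $t$ large.

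By cocompactness, a path in $G$ between elements of $\Gamma$ is followed at bounded distance by a path in the Cayley graph. This changes $|\Ad(g)X|$ by a bounded factor.
\end{proof}

\subsection{Kleinian groups}\label{sub-klein}
Let $\Gamma\subset\Mob(S^n)$, let $o$ be the centre of the ball model of $\mathbb H^{n+1}$, and let $x\in S^n$. For $\xi\in T_x^*S^n$,
\begin{equation}\label{eq-height}
|\gamma\xi|=|\gamma'(x)|^{-1}|\xi|,\qquad |\gamma'(x)|=\frac{1-|p|^2}{|x-p|^2},\quad p=\gamma^{-1}o.
\end{equation}
Use the upper half-space model in which $x=\infty$ and $o$ has height $1$. Then $|\gamma'(x)|$ is the height of $\gamma^{-1}o$, and we call it the \emph{height} of $\gamma$. Adjacent vertices of the Cayley graph give orbit points at bounded hyperbolic distance.

\begin{prop}\label{prop-klein}
The groupoid $\Gamma\ltimes S^n$ is elliptic if $\Gamma$ is convex cocompact and one-ended, or if $n\geq2$ and $\Gamma$ is a lattice.
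\end{prop}

\begin{proof}
In the first case, a bi-infinite geodesic of $\Gamma$ gives a quasi-geodesic of $\mathbb H^{n+1}$. One of its two endpoints differs from $x$, and the height tends to zero there. So the action is quasi-Anosov and Proposition \ref{prop-hyp} applies.

In the second case, $\Gamma$ acts cocompactly on the complement $X_0$ of a locally finite family, possibly empty, of open horoballs with disjoint closures. For $t>0$, each of their horospheres meets the slab $\{0<\text{height}\leq t\}$ in a path connected set: it is empty, a horizontal plane, or a sphere or spherical cap of dimension $n\geq2$ with its lowest point removed. A path in the slab between points of $X_0$ can thus be diverted around the finitely many horoballs that it meets, without leaving the slab. By cocompactness, two elements of height at most $t$ are joined in the Cayley graph through elements of height at most $Ct$, with $C$ independent of $x$ and $t$. Since $X_0$ has points of arbitrarily small height, so does $\Gamma$.
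\end{proof}

\section{Finite dimensionality}

In this section we construct a homotopy for the deformation complex, up to errors that are contracting at high frequencies.

\subsection{Two analytic lemmas}
Let $\Lambda=1+\nabla^*\nabla$ and $\|v\|_s=\|\Lambda^{s/2}v\|_{L^2}$, the norm of the Sobolev space $H^s$. By a \emph{cut-off} we mean a classical pseudodifferential operator $P$ of order $0$ on $TM$ with scalar principal symbol $0\leq\sigma(P)\leq1$. We use two standard facts \cite[\S18.1]{Hormander}. First, $f^*P(f^*)^{-1}$ is a cut-off with principal symbol $\xi\mapsto\sigma(P)(f\xi)$. Second, if $B$ has order $0$ and $|\sigma(B)|\leq\mu$ with $\mu>0$, then
\begin{equation}\label{eq-L2}
\|Bv\|_0\leq2\mu\|v\|_0+C\|v\|_{-1}.
\end{equation}
Here $C$ is controlled by $\mu$ and a fixed finite number of seminorms of $B$.

\begin{lemma}\label{lemma-LY}
Let $P$ be a cut-off, $A$ an endomorphism of $TM$ with $|A|\leq\mu$, and $f$ a diffeomorphism with $|f\xi|\geq\lambda|\xi|$ on the support of $\sigma(P)$, where $\lambda,\mu>0$. Then, for even $s\geq2$,
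\[ \|PAf^*v\|_s\leq C_0\,\mu\lambda^{-s}\|v\|_s+C_s\Big(\|v\|_{s-1}+\big(\|f\|_{C^{s+1}}+\|A\|_{C^s}\big)\|v\|_0\Big). \]
The constant $C_0$ depends only on the $C^1$ norms of $f^{\pm1}$. The constant $C_s$ depends on $s,\lambda,\mu$, on finitely many seminorms of $P$ and on the $C^{k_0}$ norms of $f^{\pm1}$ and $A$, where $k_0$ is independent of $s$.
\end{lemma}

\begin{proof}
Let $q$ be the quadratic form $q(\eta)=|f^{-1}\eta|^2$ on $T^*M$, and let $D$ be the contraction of $\nabla^s$ with $(-q)^{\otimes s/2}$. Then $E=\Lambda^{s/2}Af^*-Af^*D$ involves only derivatives of order $i\leq s-1$. Put $N_l=1+\|f\|_{C^{l+1}}+\|A\|_{C^l}$. By the chain rule and interpolation, the coefficient of $\nabla^iv$ in $Ev$ is bounded by $C_sN_{s-i}$, and
\[ N_{s-i}\|v\|_i\leq C_s(N_1\|v\|_{s-1}+N_s\|v\|_0). \]
So $\|Ev\|_0$ is bounded by the second term in the statement. The same is true of $\|Af^*v\|_{s-1}$, and therefore of $\|[\Lambda^{s/2},P]Af^*v\|_0$.

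What remains of $\Lambda^{s/2}PAf^*v$ is $f^*B\Lambda^{s/2}v$, where
\[ B=(f^*)^{-1}PAf^*\circ D\Lambda^{-s/2}. \]
This operator has order $0$, with principal symbol $\sigma(P)(\xi)\,(|\xi|/|f\xi|)^s\,f_*A$ at $f\xi$. Moreover, $D\Lambda^{-s/2}$ is the fixed operator $\nabla^s\Lambda^{-s/2}$ followed by a bundle map depending only on the $1$-jet of $f$. Hence the seminorms of $B$ needed in \eqref{eq-L2} involve a number of derivatives of $f^{\pm1}$ and $A$ that is independent of $s$. Now apply \eqref{eq-L2}.
\end{proof}

\begin{lemma}\label{lemma-fred}
Let $T$ be a linear operator on the smooth sections of a vector bundle over $M$ such that, for all even $s\geq s_0$,
\begin{equation}\label{eq-contr}
\|Tv\|_s\leq\tfrac12\|v\|_s+C_s\|v\|_{s-1}.
\end{equation}
Then $1-T$ is Fredholm of index zero on each of these $H^s$ and on smooth sections. Its kernel, and the annihilator of its image, are the same in all these spaces. If $v\in H^{s_0}$ and $(1-T)v$ is smooth, then $v$ is smooth.
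\end{lemma}

\begin{proof}
By Rellich's lemma, $1-tT$ is semi-Fredholm on $H^s$ for $0\leq t\leq1$, so its index is zero. As $s$ grows, the kernel of $1-T$ can only shrink and the annihilator of the image can only grow. Their dimensions agree, so both are constant. The other assertions follow.
\end{proof}

\subsection{The homotopy formula}
From now on $\G$ is elliptic. We first reduce this condition to finitely many inequalities. The \emph{terminal segments} of a word $w=b_m\cdots b_1$ in $S^{\pm1}$ are the words $b_i\cdots b_1$, $0\leq i\leq m$.

\begin{lemma}\label{lemma-data}
There are finite partitions of unity $(p_j)$ and $(q_\nu)$ on the cosphere bundle, elements $g_j\in\Fr$ and words $w=w_{ajk\nu}$, for $a\in S$, such that:
\begin{enumerate}
\item[(1)] $|g_j\xi|>2|\xi|$ on $\operatorname{supp}p_j$;
\item[(2)] $r_{ajk\nu}:=(wg_j)^{-1}g_ka$ belongs to $\Rel$;
\item[(3)] if $\xi\in\operatorname{supp}p_j\cap\operatorname{supp}q_\nu$ and $a\xi\in\operatorname{supp}p_k$, then $|w'g_j\xi|>2|\xi|$ for every terminal segment $w'$ of $w$.
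\end{enumerate}
The same data work for all actions that are $C^1$-close to $\rho_0$.
\end{lemma}

\begin{proof}
Choose $C\geq1$ with $|a\xi|\geq|\xi|/C$ for all $a\in S$. Applying Definition \ref{dfn-elliptic} to small multiples of $\xi$, we see that every non-zero covector has unbounded orbit. By compactness there are $p_j$ and $g_j$ with $|g_j\xi|>2RC|\xi|$ on $\operatorname{supp}p_j$.

Let $\xi\in\operatorname{supp}p_j$ and $a\xi\in\operatorname{supp}p_k$, with $|\xi|=1/2$. Then $|g_j\xi|$ and $|g_ka\xi|$ exceed $R$. So $g_j$ and $g_ka$ are joined in $\Gamma$ by a path on which $|\gamma\xi|>1=2|\xi|$. The word that labels this path also works for all covectors near $\xi$. If $(q_\nu)$ is fine enough, one word therefore works for all $\xi$ as in (3). When there is no such $\xi$, take any word satisfying (2).

The last assertion holds because the supports are compact and the inequalities are strict.
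\end{proof}

Choose cut-offs $P_j$ and $Q_\nu$ with principal symbols $p_j$ and $q_\nu$, such that $\sum P_j=\sum Q_\nu=1$. Our substitute for averaging is
\[ h^\rho:\Co\rmap\X(M),\qquad h^\rho c=\sum_jP_j\,c(g_j). \]
Let $\Rel_0\subset\Rel$ be the finite set of the relations $r_{ajk\nu}$.

\begin{prop}\label{prop-homotopy}
There is an even $s_0$ with the following property. For actions $\rho$ near $\rho_0$ one has
\begin{equation}\label{eq-homotopy}
-h^\rho\delta^\rho=1-T_0^\rho,\qquad c=-\delta^\rho h^\rho c+T_1^\rho c+\sum_{r\in\Rel_0}B_r^\rho\,c(r).
\end{equation}
For each even $s\geq s_0$, the operators $T_0^\rho$ and $T_1^\rho$ satisfy \eqref{eq-contr} and the $B^\rho_r$ are bounded on $H^s$, uniformly for $\rho$ in a neighbourhood of $\rho_0$ that may depend on $s$. In particular,
\begin{equation}\label{eq-basic}
\|c\|_s\leq C_s\Big(\|h^\rho c\|_s+\sum_{r\in\Rel_0}\|c(r)\|_s+\|c\|_{s-1}\Big).
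\end{equation}
\end{prop}

\begin{proof}
The first identity holds with $T_0^\rho=\sum_jP_jg_j^*$. For the second, let $w=w_{ajk\nu}$ and $r=r_{ajk\nu}$. Apply \eqref{eq-cocycle} to $g_ka=wg_jr$, using $\rho(r)=\id$:
\[ c(a)=c(g_j)-a^*c(g_k)+g_j^*c(w)+c(r). \]
Put $P_k^a=a^*P_k(a^*)^{-1}$. Apply $P_jP_k^aQ_\nu$ and sum over $j,k,\nu$:
\[ c(a)=h^\rho c-a^*h^\rho c+\sum_{j,k,\nu}P_jP^a_kQ_\nu\,g_j^*c(w_{ajk\nu})+\sum_{j,k,\nu}P_jP^a_kQ_\nu\,c(r_{ajk\nu}). \]
The two sums define $T_1^\rho$ and the $B_r^\rho$.

By \eqref{eq-cocycle}, $g_j^*c(w)$ is a sum of terms $\pm(w'g_j)^*c(b)$, with $b\in S$ and $w'$ a terminal segment of $w$. The cut-off $P_jP_k^aQ_\nu$ has principal symbol $p_j(\xi)p_k(a\xi)q_\nu(\xi)$. By Lemma \ref{lemma-data}, $T_0^\rho$ and $T_1^\rho$ are therefore sums of a fixed number of operators to which Lemma \ref{lemma-LY} applies with $\lambda=2$. The leading constant is $O(2^{-s})$, which is at most $1/2$ for large $s$.
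\end{proof}

Write $L=-h\delta$. By Lemma \ref{lemma-fred},
\begin{equation}\label{eq-split}
\X(M)=L\X(M)\oplus F,\qquad\dim F=\dim\ker L<\infty.
\end{equation}
Let $\pi$ be the projection onto the first summand. The finite rank operator $1-\pi$ is continuous for the norm $\|\cdot\|_{s_0}$.

\begin{proof}[Proof of Theorem \ref{thm-finite}]
We have $\ker\delta\subset\ker L$. By \eqref{eq-split}, each cocycle is cohomologous to a cocycle $c$ with $hc\in F$. For such $c$ and $s=s_0+2$ we have $\|hc\|_s\leq C\|hc\|_0\leq C\|c\|_{s-1}$. Then \eqref{eq-basic} gives $\|c\|_s\leq C\|c\|_{s-1}$. By Rellich's lemma these cocycles form a finite dimensional space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-anosov}]
The first assertion follows from Propositions \ref{prop-hyp} and \ref{prop-anosov}. For the second, Stallings' theorem gives $\Gamma=\Gamma_1*\Gamma_2$ with both factors non-trivial. For $u\in\X(M)$, the cocycle equal to $0$ on $\Gamma_1$ and to $\delta u$ on $\Gamma_2$ is exact only if $u\in\X(M)^{\Gamma_1}+\X(M)^{\Gamma_2}$.

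It remains to see that an element $\gamma\neq e$ preserves only a finite dimensional space of vector fields. Its powers form a quasi-geodesic, so every non-zero covector has unbounded $\langle\gamma\rangle$-orbit. This is all that was used above to prove that $\ker L$ is finite dimensional, so that argument applies to $\langle\gamma\rangle$.
\end{proof}

\section{Degree $2$ and deformations}

We now prove Theorem \ref{thm-moduli}. We first conjugate every tuple near $\rho_0$ into a slice, and then show that differences of actions in the slice behave like cocycles.

\subsection{Fixing the gauge}
Write $\ker L=\ker\delta\oplus K_1$ and $F=F_0\oplus F_1$, with isomorphisms
\[ J_0:\ker\delta\rmap F_0,\qquad J_1:\delta K_1\rmap F_1. \]
Extend $J_0$ to $\X(M)$ and $J_1$ to $\Co$ using $L^2$-orthogonal projections. For tuples $\rho$ near $\rho_0$ define
\[ \Phi(\rho)=\pi\sum_jP_j\log\big(\rho_0(g_j)^{-1}\rho(g_j)\big)+J_1\ell(\rho)\ \in\ L\X(M)\oplus F_1. \]
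Its differential at $\rho_0$ is $\Phi'=\pi h+J_1$. If $\Phi'\delta v=0$, then $Lv=0$ and $J_1\delta v=0$, hence $\delta v=0$. Thus
\begin{equation}\label{eq-transv}
\ker\Phi'\cap\delta\X(M)=0.
\end{equation}

\begin{prop}\label{prop-slice}
For every tuple $\rho$ near $\rho_0$ there is a unique small $u\in\X(M)$ with $J_0u=0$ and $\Phi(\varphi_u^{-1}\rho\,\varphi_u)=0$. The maps
\[ \rho\mapsto\psi_\rho:=\varphi_u,\qquad\rho\mapsto N(\rho):=\psi_\rho^{-1}\rho\,\psi_\rho \]
are smooth. The differential $N'$ of $N$ at $\rho_0$ is the projection of $\Co$ onto $\ker\Phi'$ along $\delta\X(M)$.
\end{prop}

\begin{proof}
Write $\tilde\rho=\varphi_u^{-1}\rho\,\varphi_u$. The two equations together are equivalent to
\[ \Psi(\rho,u):=\Phi(\tilde\rho)+J_0u=0. \]
The map $\Psi$ is smooth tame, being built from compositions, inversions and tame linear operators. We apply the Nash--Moser inverse function theorem \cite[Theorem III.1.1.1]{Hamilton} to $(\rho,u)\mapsto(\rho,\Psi(\rho,u))$. By \cite[Theorem II.3.1.1]{Hamilton}, it suffices to show that $D_u\Psi$ is invertible on a neighbourhood of $(\rho_0,0)$, with a continuous and tame family of inverses.

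Describe a variation $\dot u$ by the vector field $v=\Theta_u\dot u:=(d\varphi_u)^{-1}\frac{d}{dt}|_{t=0}\,\varphi_{u+t\dot u}$. Here $\Theta_u$ is a bundle automorphism depending on the $1$-jet of $u$. The resulting velocity of $\tilde\rho$ is $-\delta^{\tilde\rho}v$. By \eqref{eq-A}, $D_u\Psi\cdot\dot u=\Lin v$, where $\Lin=1-T$ and
\[ T=\sum_jP_j(1-A_j)+\sum_jP_jA_j\,\tilde\rho(g_j)^*+T',\qquad A_j=A_{\rho_0(g_j)^{-1}\tilde\rho(g_j)}. \]
The operator $T'$ collects the terms involving $1-\pi$, $J_0$ and $J_1$. It takes values in $F$, and $\|T'v\|_s\leq C_s\|v\|_{s_0}$ for all $s$, on a fixed neighbourhood of $(\rho_0,0)$.

Shrink this neighbourhood so that the $1-A_j$ are uniformly small. Apply Lemma \ref{lemma-LY} to the first sum with $f=\id$ and $\lambda=1$, and to the second with $\lambda=2$. We obtain an even $s_1>s_0$ and a neighbourhood, \emph{independent of $s$}, on which
\begin{equation}\label{eq-tame}
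\|Tv\|_s\leq\tfrac12\|v\|_s+C_s\big(\|v\|_{s-1}+\|(\ell(\rho),u)\|_{C^{s+1}}\|v\|_0\big)\qquad(s\geq s_1\text{ even}).
\end{equation}

At $(\rho_0,0)$ the operator $\Lin$ is $\Lin_0=L-J_1\delta+J_0$. If $\Lin_0v=0$, then $\Phi'\delta v=0$ and $J_0v=0$. By \eqref{eq-transv}, $\delta v=0$, and so $v=0$.

We claim that $\|v\|_{s_1}\leq C\|\Lin v\|_{s_1}$ on a smaller neighbourhood. If not, there are parameters tending to $(\rho_0,0)$ and vector fields with $\|v_i\|_{s_1}=1$ and $\|\Lin_iv_i\|_{s_1}\to0$. By \eqref{eq-tame}, $\|v_i\|_{s_1-1}$ is bounded below. A subsequence then converges in $H^{s_1-1}$ to a non-zero $v\in H^{s_1}$ with $\Lin_0v=0$. By Lemma \ref{lemma-fred}, $v$ is smooth, a contradiction.

By Lemma \ref{lemma-fred} again, $\Lin$ is invertible on $\X(M)$ throughout this neighbourhood. Absorbing $\|v\|_{s-1}$ in \eqref{eq-tame} by interpolation gives the tame estimate
\[ \|v\|_s\leq C_s\big(\|\Lin v\|_s+\|(\ell(\rho),u)\|_{C^{s+1}}\|\Lin v\|_{s_1}\big). \]
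Continuity of the inverses follows from $\Lin^{-1}-\tilde\Lin^{-1}=\Lin^{-1}(\tilde\Lin-\Lin)\tilde\Lin^{-1}$. This proves existence, uniqueness and smoothness.

Finally, $N'c\in\ker\Phi'$ and $c-N'c\in\delta\X(M)$. Together with \eqref{eq-transv}, this identifies $N'$.
\end{proof}

\subsection{Secants of the slice}
In the next lemma, the second sequence may fail to satisfy the relations by a finite dimensional error. This freedom is needed in Section \ref{sec-rigidity}. We write $e^X$ for the time one flow of a vector field $X$.

\begin{lemma}\label{lemma-secant}
Let $\g\subset\X(M)$ be a finite dimensional subspace, possibly zero. Let $\rho_i\neq\rho_i'$ be tuples converging to $\rho_0$, with $\Phi(\rho_i)=\Phi(\rho_i')=0$. Assume that the $\rho_i$ are actions and that, for each $r\in\Rel$,
\[ \rho_i'(r)=\psi_i^{-1}e^{X_{i,r}}\psi_i,\qquad X_{i,r}\in\g,\quad X_{i,r}\to0,\quad\psi_i\to\id. \]
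Then, along a subsequence, there are $\varepsilon_i>0$ such that $(\ell(\rho_i')-\ell(\rho_i))/\varepsilon_i$ converges in $L^2$ to a smooth $c\neq0$, with $\Phi'c=0$ and $c(r)\in\g$ for all $r\in\Rel$.
\end{lemma}

\begin{proof}
Fix an even $s>\max\{s_0,\dim M\}$. Put $c_i(a)=\log(\rho_i(a)^{-1}\rho_i'(a))$ and $\varepsilon_i=\|c_i\|_s$, and extend $c_i$ to $\Fr$ using $\rho_i$. Then $c_i\to0$ in $C^\infty$. Error terms are measured in $H^s$.

We apply Taylor's formula along the curve of tuples $\rho_i(a)\varphi_{tc_i(a)}$, $0\leq t\leq1$. The second $t$-derivative of a fixed word is a sum of products of two factors $c_i$, at most one of which is differentiated, and then only once. These factors are composed with diffeomorphisms and multiplied by coefficients, all bounded in $C^\infty$. As $H^s$ is an algebra, the remainders are $O(\|c_i\|_s\|c_i\|_{s+1})=o(\varepsilon_i)$. The endomorphisms \eqref{eq-A} that occur tend to $1$ in $C^\infty$. Hence
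\begin{gather}
\ell(\rho_i')-\ell(\rho_i)=c_i+o(\varepsilon_i),\qquad\log\rho_i'(r)=c_i(r)+o(\varepsilon_i)\quad(r\in\Rel),\label{eq-taylor1}\\
0=\Phi(\rho_i')-\Phi(\rho_i)=\pi h^{\rho_i}c_i+J_1c_i+o(\varepsilon_i).\label{eq-taylor2}
\end{gather}

Since $1-\pi$ and $J_1$ have finite rank and are continuous on $H^{s-1}$, \eqref{eq-taylor2} gives
\[ \|h^{\rho_i}c_i\|_s\leq C\|c_i\|_{s-1}+o(\varepsilon_i). \]
Next, $\log\rho_i'(r)=X_{i,r}+o(|X_{i,r}|)$, and all norms on $\g$ are equivalent. Taking $L^2$ norms in \eqref{eq-taylor1} gives $|X_{i,r}|\leq C\|c_i\|_0+o(\varepsilon_i)$. Therefore
\begin{equation}\label{eq-rel}
c_i(r)=X_{i,r}+o(\varepsilon_i),\qquad\|c_i(r)\|_s\leq C\|c_i\|_{s-1}+o(\varepsilon_i).
\end{equation}

Now \eqref{eq-basic}, applied to the actions $\rho_i$, yields $\varepsilon_i\leq C\|c_i\|_{s-1}$ for large $i$. So a subsequence of $c_i/\varepsilon_i$ converges in $H^{s-1}$ to a non-zero $c\in H^s$. Passing to the limit in \eqref{eq-taylor2} and \eqref{eq-rel}, we get $\Phi'c=0$ and $c(r)\in\g$. In particular $hc\in F$ and the $c(r)$ are smooth. By \eqref{eq-homotopy}, $(1-T_1)c$ is smooth, and by Lemma \ref{lemma-fred} so is $c$.
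\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moduli}]
The projection $N'$ identifies $\Hd^2(\G)$ with the finite dimensional space $V=Z\cap\ker\Phi'$. Let $\Pi:\Co\to V$ be the $L^2$-orthogonal projection and define
\[ \kappa=\Pi\circ\ell\circ N. \]
Then (i) holds by construction.

If (ii) fails on every neighbourhood, there are actions $\rho_i,\rho_i'\to\rho_0$ with $\kappa(\rho_i)=\kappa(\rho_i')$ and $N(\rho_i)\neq N(\rho_i')$. Apply Lemma \ref{lemma-secant} to $N(\rho_i)$ and $N(\rho_i')$, with $\g=0$. It gives a non-zero $c\in V$ with $\Pi c=0$, which is absurd.

In case (iii) we have $J_0=0$. If $\rho'=\chi^{-1}\rho\chi$ with $\chi$ close to the identity, then the uniqueness in Proposition \ref{prop-slice} gives $\psi_\rho=\chi\psi_{\rho'}$. Hence $N(\rho)=N(\rho')$.
\end{proof}

\section{Applications to rigidity}\label{sec-rigidity}

\begin{proof}[Proof of Corollary \ref{crl-rigid}]
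In (i), $\kappa$ is constant, so $\psi_\rho^{-1}\rho\,\psi_\rho=\rho_0$ for all actions $\rho$ near $\rho_0$. Since $\psi_\rho$ depends smoothly on $\rho$, Remark \ref{rmk-strict} gives the statement on strict deformations. In (ii), the map $b\mapsto\kappa(\rho_b)$ is a submersion at $0$. So for $\rho$ near $\rho_0$ there is a small $b$ with $\kappa(\rho_b)=\kappa(\rho)$.
\end{proof}

Part (ii) requires a smooth family, whereas representation varieties are often singular. The following version has no such restriction.

\begin{thm}\label{thm-relative}
Let $\G$ be elliptic, and assume that $\rho_0$ takes values in a Lie group $G$ acting smoothly and effectively on $M$, with Lie algebra $\g\subset\X(M)$. If
\[ H^1(\Gamma,\X(M)/\g)=0, \]
then every action close to $\rho_0$ is conjugate, by a diffeomorphism close to the identity, to a homomorphism $\Gamma\to G$ close to $\rho_0$.
\end{thm}

\begin{proof}
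Let $V=N'(\g^S)$, let $\Pi$ be the $L^2$-orthogonal projection onto $V$, and put $\kappa_G=\Pi\circ\ell\circ N$. The restriction of $\kappa_G$ to the manifold of tuples $G^S$ is a submersion at $\rho_0$. Given actions $\rho_i\to\rho_0$, we can therefore choose tuples $\sigma_i\to\rho_0$ in $G^S$ with $\kappa_G(\sigma_i)=\kappa_G(\rho_i)$.

Suppose that $N(\sigma_i)\neq N(\rho_i)$ for infinitely many $i$. For $r\in\Rel$, the elements $\sigma_i(r)$ tend to the identity in $G$, so Lemma \ref{lemma-secant} applies to $N(\rho_i)$ and $N(\sigma_i)$. It gives $c\neq0$ with $\Phi'c=0$, $\Pi c=0$ and $c(\Rel)\subset\g$. Modulo $\g$, $c$ is a cocycle of $\Gamma$. By hypothesis, $c\in\g^S+\delta\X(M)$. Hence $c=N'c\in V$, which contradicts $\Pi c=0$.

So $\rho_i$ is conjugate to $\sigma_i$ by $\psi_{\rho_i}\psi_{\sigma_i}^{-1}$ for all large $i$. In particular, $\sigma_i$ satisfies the relations of $\Gamma$.
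\end{proof}

\begin{rmk}[Related to foliations]\label{rmk-fol}
Let $\Gamma$ be the fundamental group of a closed manifold $B$, and let $\mathcal F$ be the suspension foliation on $(\tilde B\times M)/\Gamma$. Its monodromy groupoid is Morita equivalent to $\Gamma\ltimes M$, so the two have the same deformation cohomology \cite{CMS}. A foliation close to $\mathcal F$ is transverse to the fibres, hence is the suspension of an action close to $\rho_0$. Conjugate actions have diffeomorphic suspensions. The results above therefore also describe the foliations near $\mathcal F$.
\end{rmk}

\section{The conformal case}

It remains to verify the hypothesis of Theorem \ref{thm-relative} for Kleinian groups. Let $G=\Mob(S^n)$, with Lie algebra $\g$, and let $W$ be the space of smooth $1$-forms on $S^n$ with values in densities. Integration pairs $W$ invariantly with $\X(S^n)$, and
\begin{equation}\label{eq-weight}
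|\gamma^*\omega|(x)=|\gamma'(x)|^{n+1}\,|\omega|(\gamma x)\qquad(\omega\in W).
\end{equation}
We will embed $\X(S^n)/\g$ into $W$, and then use the fact that the exponent in \eqref{eq-weight} is the dimension of hyperbolic space.

\subsection{An intertwining operator}
The operator in the next lemma is a normalized Knapp--Stein operator. Its spectrum, and the method of computing it, are due to Branson, \'Olafsson and {\O}rsted \cite{BOO}. We include the short verification.

\begin{lemma}\label{lemma-KS}
There is an exact sequence of $G$-modules
\[ 0\rmap\g\rmap\X(S^n)\stackrel{I}{\rmap}W\rmap\g^*\rmap0. \]
\end{lemma}

\begin{proof}
Identify $W$ with $\X(S^n)$ by the round metric, and let $\Delta=\nabla^*\nabla$. The $O(n+1)$-types of $\X(S^n)$ are the spaces $E_j$ of gradients of spherical harmonics, with Young diagram $(j)$, and the spaces $C_j$ of divergence free fields with Young diagram $(j,1)$, for $j\geq1$. (If $n=1$, then $C_j=0$ for $j\geq2$.) The eigenvalues of $\Delta$ are
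\[ j(j+n-1)-(n-1)\ \text{ on }E_j,\qquad j(j+n-1)-1\ \text{ on }C_j, \]
and $\g=E_1\oplus C_1$. Put $m_j=(j-1)j\cdots(j+n)$, and let $I$ act as $-2m_j$ on $E_j$ and as $nm_j$ on $C_j$. These eigenvalues vanish only for $j=1$ and grow polynomially. So $I$ is continuous on smooth sections, its kernel is $\g$, and its image is the annihilator of $\g$.

The operator $I$ commutes with $O(n+1)$. It remains to treat the conformal fields $Y=\operatorname{grad}f$, with $f$ a linear function. From $\nabla Y=-f\cdot\id$ and $[\Delta,f]=nf-2\nabla_Y$, the Lie derivative along $Y$ is
\[ \tfrac12\big(-[\Delta,f]+(n+2)f\big)\ \text{ on }\X(S^n),\qquad\tfrac12\big(-[\Delta,f]-(n+2)f\big)\ \text{ on }W. \]
Suppose that multiplication by $f$ connects a type on which $(\Delta,I)=(\lambda,a)$ to a type on which $(\Delta,I)=(\lambda',a')$. The intertwining condition is
\[ a'(\lambda'-\lambda-n-2)=a(\lambda'-\lambda+n+2), \]
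which is symmetric in the two types. Tensoring with $\R^{n+1}$ adds or removes one box, so only three cases arise. For $E_j\to E_{j+1}$ and $C_j\to C_{j+1}$ we have $\lambda'-\lambda=2j+n$, and the condition reads $m_{j+1}(j-1)=m_j(j+n+1)$. For $E_j\to C_j$ we have $\lambda'-\lambda=n-2$, and it reads $nm_j\cdot(-4)=(-2m_j)\cdot2n$. Both identities hold.
\end{proof}

\subsection{A vanishing theorem}

\begin{prop}\label{prop-vanish}
If $\Gamma\subset G$ is discrete and $\Gamma\ltimes S^n$ is elliptic, then $H^1(\Gamma,W)=0$.
\end{prop}

\begin{proof}
Let $c:\Gamma\to W$ satisfy \eqref{eq-cocycle}. Fix $x\in S^n$, and use the half-space model and the heights of Subsection \ref{sub-klein}. By \eqref{eq-weight},
\begin{equation}\label{eq-edge}
|c(a\gamma)(x)-c(\gamma)(x)|\leq C|\gamma'(x)|^{n+1}\qquad(a\in S^{\pm1}).
\end{equation}

\emph{Step 1: a limit.} Fix a non-zero $\xi\in T_x^*S^n$. For each $\gamma\in\Gamma$ choose $j$ with $p_j(\gamma\xi)>0$, and put $\tau(\gamma)=g_j\gamma$. By Lemma \ref{lemma-data}(1) and \eqref{eq-height}, $\tau$ moves vertices by a bounded distance and at least halves their height. By \eqref{eq-edge}, the limit $u_\gamma(x)=-\lim_kc(\tau^k\gamma)(x)$ exists, and
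\begin{equation}\label{eq-limit}
|c(\gamma)(x)+u_\gamma(x)|\leq C|\gamma'(x)|^{n+1}.
\end{equation}

\emph{Step 2: the limit does not depend on $\gamma$.} Join $\gamma_1$ to $\gamma_2$ by a path, and let $t$ bound the heights on it. Apply Lemma \ref{lemma-data}(2) and (3) to each edge $\{\gamma,a\gamma\}$ of the path, at the covector $\gamma\xi$. We obtain a path from $\tau\gamma_1$ to $\tau\gamma_2$ with heights at most $t/2$, lying within a uniformly bounded distance of the old path. Its orbit points therefore lie within Euclidean distance $Ct$ of the old ones.

Iterating, we find paths from $\tau^k\gamma_1$ to $\tau^k\gamma_2$ whose orbit points have height at most $2^{-k}t$ and lie in a bounded subset of $\R^{n+1}$ independent of $k$. After deleting loops, each of these paths has distinct vertices.

The hyperbolic unit ball around a point of height $y$ has Euclidean volume proportional to $y^{n+1}$. Since $\Gamma$ is discrete, the balls around the points $\gamma^{-1}o$, $\gamma\in\Gamma$, overlap with bounded multiplicity. Those belonging to the $k$-th path lie in a region of Euclidean volume $O(2^{-k})$. Hence the sum of $|\gamma'(x)|^{n+1}$ along this path is $O(2^{-k})$. By \eqref{eq-edge}, $u_{\gamma_1}(x)=u_{\gamma_2}(x)$. Call the common value $u(x)$.

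\emph{Step 3: $c=\delta u$.} By \eqref{eq-limit}, $u(x)=-\lim c(\gamma_k)(x)$ for every sequence with $|\gamma_k'(x)|\to0$. Given $g\in\Gamma$, choose such a sequence for the point $gx$. Letting $k\to\infty$ in
\[ c(\gamma_kg)(x)=c(g)(x)+(g^*c(\gamma_k))(x), \]
we get $c(g)(x)=(g^*u)(x)-u(x)$.

\emph{Step 4: $u$ is smooth.} Fix $x_0$ and let $\gamma_k=\tau^k(e)$ be the sequence of Step 1 for $x_0$, so that $\gamma_{k+1}=g_{j_k}\gamma_k$. The points $z_k=\gamma_k^{-1}o$ are bounded in the half-space model and have height at most $2^{-k}$. In the ball model they therefore stay away from $x_0$, and $1-|z_k|^2=O(2^{-k})$. Up to an orthogonal transformation, $\gamma_k$ is the map
\[ x\longmapsto(1-|z_k|^2)\frac{x-z_k}{|x-z_k|^2}-z_k. \]
So on a fixed neighbourhood $U$ of $x_0$, each derivative of $\gamma_k$ of positive order is $O(2^{-k})$. By Step 3,
\[ u=-\sum_{k\geq0}\gamma_k^*\,c(g_{j_k})\qquad\text{on }U. \]
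Only finitely many sections $c(g_j)$ occur, so this series converges in $C^\infty(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-klein}]
Since the centralizer of $\Gamma$ is discrete and $\g\cong\g^*$, we have $(\g^*)^\Gamma=0$. Lemma \ref{lemma-KS} gives an exact sequence
\[ (\g^*)^\Gamma\rmap H^1(\Gamma,\X(S^n)/\g)\rmap H^1(\Gamma,W), \]
and the last term vanishes by Proposition \ref{prop-vanish}. So Theorem \ref{thm-relative} applies.

In cases (a) and (b), ellipticity is Proposition \ref{prop-klein}. An element of $\g^\Gamma$ vanishes at the fixed points of all loxodromic elements of $\Gamma$, hence on the limit set, which is infinite. A non-zero element of $\g$ with at least three zeros is conjugate to an infinitesimal rotation, so its zero set lies in a round sphere of codimension two. Hence $\g^\Gamma=0$, and the centralizer of $\Gamma$ is discrete.
\end{proof}

\begin{thebibliography}{99}

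\bibitem{BT} V.~Baladi and M.~Tsujii. Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms. \emph{Ann. Inst. Fourier}, 57:127--154, 2007.

\bibitem{BNS} R.~Bieri, W.~D. Neumann, and R.~Strebel. A geometric invariant of discrete groups. \emph{Invent. Math.}, 90:451--477, 1987.

\bibitem{Bowditch} B.~H. Bowditch. Connectedness properties of limit sets. \emph{Trans. Amer. Math. Soc.}, 351:3673--3686, 1999.

\bibitem{BOO} T.~Branson, G.~\'Olafsson, and B.~{\O}rsted. Spectrum generating operators and intertwining operators for representations induced from a maximal parabolic subgroup. \emph{J. Funct. Anal.}, 135:163--205, 1996.

\bibitem{CMS} M.~Crainic, J.~N. Mestre, and I.~Struchiner. Deformations of Lie groupoids. \emph{Int. Math. Res. Not. IMRN}, (21):7662--7746, 2020.

\bibitem{FRS} F.~Faure, N.~Roy, and J.~Sj\"ostrand. Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances. \emph{Open Math. J.}, 1:35--81, 2008.

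\bibitem{Fisher} D.~Fisher. First cohomology and local rigidity of group actions. arXiv:math/0505520.

\bibitem{GR} H.~Garland and M.~S. Raghunathan. Fundamental domains for lattices in ($\R$-)rank $1$ semisimple Lie groups. \emph{Ann. of Math. (2)}, 92:279--326, 1970.

\bibitem{Ghys1} \'E.~Ghys. D\'eformations de flots d'Anosov et de groupes fuchsiens. \emph{Ann. Inst. Fourier}, 42:209--247, 1992.

\bibitem{Ghys2} \'E.~Ghys. Rigidit\'e diff\'erentiable des groupes fuchsiens. \emph{Publ. Math. IH\'ES}, 78:163--185, 1993.

\bibitem{GGKW} F.~Gu\'eritaud, O.~Guichard, F.~Kassel, and A.~Wienhard. Anosov representations and proper actions. \emph{Geom. Topol.}, 21:485--584, 2017.

\bibitem{Hamilton} R.~S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc. (N.S.)}, 7:65--222, 1982.

\bibitem{Hormander} L.~H\"ormander. \emph{The analysis of linear partial differential operators III}. Springer-Verlag, Berlin, 1985.

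\bibitem{Kanai} M.~Kanai. A new approach to the rigidity of discrete group actions. \emph{Geom. Funct. Anal.}, 6:943--1056, 1996.

\bibitem{KLP} M.~Kapovich, B.~Leeb, and J.~Porti. Anosov subgroups: dynamical and geometric characterizations. \emph{Eur. J. Math.}, 3:808--898, 2017.

\bibitem{KS} A.~Katok and R.~J. Spatzier. Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions. \emph{Proc. Steklov Inst. Math.}, 216:287--314, 1997.

\bibitem{Labourie} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165:51--114, 2006.

\bibitem{Mane} R.~Ma\~n\'e. Quasi-Anosov diffeomorphisms and hyperbolic manifolds. \emph{Trans. Amer. Math. Soc.}, 229:351--370, 1977.

\bibitem{Sullivan} D.~Sullivan. Quasiconformal homeomorphisms and dynamics II: Structural stability implies hyperbolicity for Kleinian groups. \emph{Acta Math.}, 155:243--260, 1985.

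\bibitem{Swarup} G.~A. Swarup. On the cut point conjecture. \emph{Electron. Res. Announc. Amer. Math. Soc.}, 2:98--100, 1996.

\bibitem{Weil} A.~Weil. Remarks on the cohomology of groups. \emph{Ann. of Math. (2)}, 80:149--157, 1964.

\bibitem{Yue} C.~Yue. Smooth rigidity of rank-1 lattice actions on the sphere at infinity. \emph{Math. Res. Lett.}, 2:327--338, 1995.

\bibitem{Zimmer} R.~J. Zimmer. Infinitesimal rigidity for smooth actions of discrete subgroups of Lie groups. \emph{J. Differential Geom.}, 31:301--322, 1990.

\end{thebibliography}

\end{document}
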